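\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\title{Convex summation of double Fourier series\\ and Besicovitch sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{{\it 2020 Mathematics Subject Classification}.
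Primary 42B08; Secondary 42B25.
\endgraf
{\it Key words and phrases}.
double Fourier series, Carleson--Hunt inequality, polygonal partial sum,
convex body, Besicovitch set, tree system.}}

\begin{abstract}
We study the partial sums of double Fourier series over the dilates of a planar convex body.
For a polygon, C.~Fefferman proved that the maximal partial sum operator is bounded on $L^2$.
We show that the bound cannot be taken independent of the polygon,
and that the operator is unbounded on $L^2$ for a strictly convex body with $C^\infty$ boundary.
It is also unbounded for a body whose curvature is bounded below,
and for most convex bodies in the sense of Baire category.
The proof combines Besicovitch sets with the tree systems
known from rearrangements of orthogonal series.
The case of the disc and the weak type inequality are not decided here.
\end{abstract}

\section{Introduction}\label{sec:intro}

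In 1966, Carleson~\cite{Carleson} proved that the Fourier series
of a square integrable function of one variable converges almost everywhere.
Hunt~\cite{Hunt} then obtained the maximal inequality
\begin{equation}\label{CH}
 \Big\|\sup_{R>0}|S_Rf|\Big\|_{L^p}\le C_p\|f\|_{L^p},\qquad 1<p<\infty,
\end{equation}
for the partial sums $S_Rf$.

In two variables the situation depends on the shape of the partial sums.
In 1971, C.~Fefferman~\cite{Fefferman-div} showed that the sums over arbitrary rectangles
may diverge everywhere, even for a continuous function.
In the same year he proved in \cite{Fefferman-conv} that \eqref{CH} remains true
for the sums over the dilates of one fixed convex polygon.
For squares see also Tevzadze~\cite{Tevzadze} and Sj\"olin~\cite{Sjolin},
and for a recent variational refinement see Dabhi~\cite{Dabhi}.

For the dilates of a disc, or of any smooth convex body,
Besicovitch sets rule out \eqref{CH} for all $p\ne2$
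(Fefferman~\cite{Fefferman-ball}; see also \cite[Section~9]{Lacey}).
This argument says nothing about $p=2$, where each partial sum is an orthogonal projection.
Whether circular partial sums of $L^2$ functions converge almost everywhere
is the two-dimensional Luzin problem, and it is open.
For Fourier integrals, convergence is known along lacunary radii \cite{CRV}.
There are counterexamples in $L^2$ for related problems.
Karagulyan~\cite{Kar1,Kar2} treated half-planes with varying normals,
triangles of varying shape and eccentric discs,
and Zhang~\cite{Zhang} recently treated eigenfunction expansions for non-flat metrics on the torus.
None of these concerns the dilates of a fixed convex set.

For a polygon with $N$ sides, Fefferman's argument splits the plane into $N$ sectors
and applies the one-dimensional theorem in each of them.
On $L^2(\R^2)$ this gives the constant $O(\sqrt N)$.
One is led to two questions.
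Can the $L^2$ constant be taken independent of the polygon?
Does \eqref{CH} hold with $p=2$ for every convex body in the plane?
A positive answer to either would solve the Luzin problem.
For polygons with many sides and their connection with circular summation,
see the surveys of Lacey~\cite[Section~9]{Lacey} and of Di~Plinio and Parissis~\cite[\S4.9]{DP}.
As far as we know, no lower bound tending to infinity was available on $L^2$.
In this paper we answer both questions in the negative.

We write $\T=\R/\Z$ and $e(s)=e^{2\pi is}$.
Let $\cK$ be the set of all compact convex subsets of $\R^2$ having the origin as an interior point.
With the Hausdorff metric it is a Baire space.
For $\Omega\in\cK$, $f\in L^2(\T^2)$ and $F\in L^2(\R^2)$, put
\begin{equation*}
 S_R^\Omega f(z)=\sum_{m\in\Z^2\cap R\Omega}\hat f(m)e(m\cdot z),
 \qquad
 \sigma_R^\Omega F(z)=\int_{R\Omega}\hat F(\zeta)e(\zeta\cdot z)\,d\zeta,
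\end{equation*}
and
\begin{equation*}
 S_*^\Omega f=\sup_{R>0}|S_R^\Omega f|,
 \qquad
 \sigma_*^\Omega F=\sup_{R>0}|\sigma_R^\Omega F|.
\end{equation*}
We denote by $\|S_*^\Omega\|$ and $\|\sigma_*^\Omega\|$ the norms, possibly infinite,
of these operators on $L^2$.

The first theorem answers the second question.
It shows that neither smoothness nor a lower bound for the curvature is sufficient.

\begin{thm}\label{thm:body}
There exist a centrally symmetric, strictly convex body $\Omega\in\cK$
and functions $f\in L^2(\T^2)$, $F\in L^2(\R^2)$ such that
\begin{equation}\label{fail}
 S_*^\Omega f\notin L^2(\T^2),\qquad \sigma_*^\Omega F\notin L^2(\R^2).
\end{equation}
The body can be chosen with either one of the following properties.
\begin{enumerate}
\item
$\partial\Omega$ is of class $C^\infty$, and its curvature is positive except at two points.
\item
$\partial\Omega$ is of class $C^{1,\alpha}$ for every $\alpha<1$.
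Outside two points it is of class $C^\infty$,
with curvature bounded below by a positive constant.
\end{enumerate}
\end{thm}

The next theorem answers the first question,
with a lower bound in terms of the number of dilates.

\begin{thm}\label{thm:polygon}
\begin{enumerate}
\item
There are equiangular convex polygons $P_N\in\cK$ with $N$ sides, $N\ge3$, such that
\begin{equation*}
 \|S_*^{P_N}\|\to\infty\quad\text{and}\quad\|\sigma_*^{P_N}\|\to\infty
 \qquad\text{as}\quad N\to\infty.
\end{equation*}
\item
There is an absolute constant $c>0$ with the following property.
For every integer $L\ge16$ there exist a polygon $P\in\cK$, radii $R_1,\dots,R_L$
and a trigonometric polynomial $f\ne0$ such that
\begin{equation*}
 \Big\|\max_{1\le\lambda\le L}|S_{R_\lambda}^Pf|\Big\|_{L^2(\T^2)}
 \ge c\sqrt{\log\log L}\;\|f\|_{L^2(\T^2)}.
\end{equation*}
\end{enumerate}
\end{thm}

\begin{rem}
In the setting of (ii), the Rademacher--Menshov theorem gives the upper bound $O(\log L)$
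for every convex body.
We do not know the true order in $L$.
\end{rem}

Our last theorem says that this failure is the typical behavior.
In particular, it occurs for bodies arbitrarily close to the disc.

\begin{thm}\label{thm:generic}
For every $\Omega$ in a dense $G_\delta$ subset of $\cK$
there exist $f\in L^2(\T^2)$ and $F\in L^2(\R^2)$ satisfying \eqref{fail}.
\end{thm}

\begin{rem}\label{rem:scope}
These theorems concern the strong type inequality.
They do not give divergence on a set of positive measure,
and they do not apply to the disc itself.
See Section~\ref{sec:circle}.
\end{rem}

The proof uses a classical device from the theory of rearranged orthogonal series,
which goes back to work of Kolmogorov, Zahorski, Ul'yanov and Olevskii (see \cite{KS}).
We use it in the form of the tree systems of \cite{Kar1}.
There, functions are attached to the vertices of a binary tree,
and each one is supported where its parent has a prescribed sign.
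Such a cut-off is not available to us, because it would spread the spectrum over many dilates of $\Omega$.
Instead we use Besicovitch sets to push the unwanted part of each function onto a set of very small measure.
Almost all of the $L^2$ norm is then carried by these small sets and is of no use to the tree.
The main point is that new trees can be built on the small sets, repeatedly,
until a fixed proportion of the norm has been used.

In Section~\ref{sec:waves} we introduce exponential sums with frequencies near a convex polygonal line
and state the basic lower bound for them.
Section~\ref{sec:beams} contains the geometric part of the argument.
In Section~\ref{sec:induction} we prove the lower bound by induction,
and in Section~\ref{sec:proof} we derive the three theorems from it.
Section~\ref{sec:circle} describes what remains open for circular partial sums.

\section{Waves on convex polygonal lines}\label{sec:waves}

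Let $\Sigma=\T\times[0,1]$ with Lebesgue measure, and write $z=(x,t)$ for its points.
In Sections~\ref{sec:waves}--\ref{sec:induction} all sets and functions are measurable,
complements are taken in $\Sigma$, integrals without a domain are over $\Sigma$,
and $\|\cdot\|$ is the norm of $L^2(\Sigma)$.

Let $p_0=(\xi_0,h_0)\in\Z\times\R$, let $V$ be a nonempty bounded open interval,
and let $\Lambda\subset\Z$ be finite and nonempty.
A \emph{wave of type} $(p_0,V,\Lambda)$ is a sum
\begin{equation}\label{wave}
 u(x,t)=\sum_{j=1}^{J}c_j\,e\big(\xi_jx+(\ell_j-h_j)t\big),
\end{equation}
in which $c_j\in\mathbb C$, $\ell_j\in\Lambda$, $h_j\in\R$,
the numbers $\xi_0<\xi_1<\dots<\xi_J$ are integers, and the \emph{slopes}
\begin{equation*}
 \frac{h_j-h_{j-1}}{\xi_j-\xi_{j-1}},\qquad j=1,\dots,J,
\end{equation*}
form a nondecreasing sequence in $V$.
A wave is always given together with these data.
We call $\ell_j$ the \emph{labels}, $\xi_1$ the \emph{lowest frequency}
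and $(\xi_J,h_J)$ the \emph{end point} of $u$.

Let $u^{(\ell)}$ be the sum of the terms with label $\ell$, and put
\begin{equation*}
 T_\lambda u=\sum_{\ell\le\lambda}u^{(\ell)},\qquad u^*=\max_{\lambda\in\Z}|T_\lambda u|.
\end{equation*}
The terms of \eqref{wave} are orthogonal in $x$. Hence
\begin{equation}\label{trivial}
 \|u\|^2=\sum_j|c_j|^2,
 \qquad
 \|u^*\|\le\sum_{\ell\in\Lambda}\|u^{(\ell)}\|\le(\#\Lambda)^{1/2}\|u\|.
\end{equation}
The points $(\xi_j,h_j)$ lie on the graph of a convex function $H$,
and $T_\lambda u$ is the part of $u$ with frequencies in the convex region
$\{(\xi,\tau):\tau+H(\xi)\le\lambda\}$.
Our results follow from the next theorem, which is proved in Section~\ref{sec:induction}.

\begin{thm}\label{thm:wave}
Let $n\in\N$, $Q=2^n-1$ and $L_n=Q^Q$.
Then there is a wave $u\ne0$, with positive lowest frequency and labels in $\{1,\dots,L_n\}$, such that
\begin{equation*}
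 \|u^*\|^2\ge\frac n{2000}\,\|u\|^2.
\end{equation*}
\end{thm}

We say that a wave $u$ \emph{continues} a wave $U$ if the point $p_0$ of $u$ is the end point of $U$
and no slope of $u$ is smaller than a slope of $U$.
Then $U+u$ is a wave, $T_\lambda(U+u)=T_\lambda U+T_\lambda u$, and $\|U+u\|^2=\|U\|^2+\|u\|^2$.
The following lemma allows us to add lower bounds for $U^*$ and $u^*$.

\begin{lem}\label{lem:add}
Let $U$ be a wave, $Y\subset\Sigma$, $\Lambda\subset\Z$ a finite set, and $K,\eta>0$.
Then there exist $\Xi$ and $\ve>0$ such that
\begin{equation*}
 \int_{Y\cup Z}\big((U+u)^*\big)^2\ge\int_Y(U^*)^2+\int_Z(u^*)^2-\eta
\end{equation*}
whenever $|Z|<\ve$ and $u$ is a wave continuing $U$,
with labels in $\Lambda$, lowest frequency greater than $\Xi$ and $\|u\|\le K$.
\end{lem}

\begin{proof}
Let $B=\sup U^*$. Choose a measurable function $\lambda(z)$ with $|T_{\lambda(z)}U(z)|=U^*(z)$, and put
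\begin{equation*}
 g(z)=1_Y(z)\,T_{\lambda(z)}U(z),\qquad h(z)=T_{\lambda(z)}u(z).
\end{equation*}
On $Y\setminus Z$ we use $((U+u)^*)^2\ge|g+h|^2\ge|g|^2+2\re(\bar gh)$.
On $Z$ we use $((U+u)^*)^2\ge(u^*)^2-2Bu^*$.
Since $|g|\le B$ and $|h|\le u^*$, we get
\begin{equation*}
 \int_{Y\cup Z}\big((U+u)^*\big)^2
 \ge\int_Y(U^*)^2+\int_Z(u^*)^2-B^2|Z|-4B\int_Zu^*-2\left|\int\bar gh\right|.
\end{equation*}
By \eqref{trivial} we have $\int_Zu^*\le K(\ve\,\#\Lambda)^{1/2}$.
Let $\Pi_\Xi$ be the orthogonal projection of $L^2(\Sigma)$ onto the $x$-frequencies greater than $\Xi$.
Then
\begin{equation*}
 \left|\int\bar gh\right|
 =\left|\sum_{\ell\in\Lambda}\int\bar g\,1_{\{\lambda\ge\ell\}}\,u^{(\ell)}\right|
 \le K\sum_{\ell\in\Lambda}\big\|\Pi_\Xi\big(g1_{\{\lambda\ge\ell\}}\big)\big\|.
\end{equation*}
The last sum does not depend on $u$ and tends to $0$ as $\Xi\to\infty$.
\end{proof}

\section{Results related to Besicovitch sets}\label{sec:beams}

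A \emph{beam} of velocity $v\in\R$ is a function on $\Sigma$ of the form
\begin{equation*}
 b(x,t)=a(x-vt),
\end{equation*}
where $a:\T\to[0,\infty)$ takes finitely many values.
For an interval $V$, let $\cB(V)$ be the set of finite sums of beams with velocities in $V$.
The purpose of this section is the following theorem.

\begin{thm}\label{thm:beams}
Let $V$ be a nonempty bounded open interval, $\rho\in\cB(\overline V)$, $E\subset\Sigma$ and $\delta>0$.
Then there exists $\rho'\in\cB(V)$ such that
\begin{equation*}
 \int\rho'=\int\rho
 \qquad\text{and}\qquad
 \big|\{|\rho'-\rho1_E|>\delta\}\big|<\delta.
\end{equation*}
\end{thm}

Thus $\rho$ is nearly unchanged on $E$, while the mass that it had outside $E$ is moved to a small set.
This is an analog, for densities, of the theorem of Davies~\cite{Davies} on covering by lines
and of Falconer's theorem~\cite{Falconer} on prescribed projections.
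We prove it with two lemmas.
The first is a variant of the binary construction of a Besicovitch set (see Keich~\cite{Keich}).
We take the ratio slightly below $1/2$, so that the lines separate on both sides of the time interval.

\begin{lem}\label{lem:Bes}
Let $I=[\alpha,\beta]\subset[0,1]$, $v\in\R$, $\delta>0$ and $0<\eta<1/4$.
There is a constant $C=C(\delta,\eta)$ such that, for every $n\in\N$,
some $g_n\in\cB([v,v+\eta])$ has the following properties.
\begin{enumerate}
\item
For each $t$, the function $g_n(\cdot,t)$ has integral $1$
and is supported within distance $2\eta$ of $vt$.
\item
$g_n(x,t)\le C$ if $\dist(t,I)\ge\delta$.
\item
$|\{(x,t):t\in I,\ g_n(x,t)\ne0\}|\le2/n$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $t_j=\alpha+j(\beta-\alpha)/n$ and $r=\frac12\big(1+\frac1{n\delta}\big)^{-1}$.
For $\omega\in\{0,1\}^n$ let
\begin{equation*}
 x_\omega(t)=vt+\eta\sum_{j=1}^n\omega_jr^j(t-t_j).
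\end{equation*}
Let $g_n(\cdot,t)$ be $\eta^{-1}$ times the sum of the indicator functions
of the $2^n$ arcs of length $\eta2^{-n}$ centered at the points $x_\omega(t)$.
Then $g_n\in\cB([v,v+\eta])$ and (i) holds.

Suppose that $\dist(t,I)\ge\delta$, and put $d_j=r^j|t-t_j|$. Since
\begin{equation*}
 |t-t_{j+1}|\le|t-t_j|+\frac1n\le\Big(1+\frac1{n\delta}\Big)|t-t_j|,
\end{equation*}
we have $d_{j+1}\le d_j/2$.
If $\omega$ and $\omega'$ first differ at the place $j$, then
\begin{equation*}
 |x_\omega(t)-x_{\omega'}(t)|\ge\eta(d_j-d_{j+1}-\dots-d_n)\ge\eta d_n\ge\eta\delta e^{-1/\delta}2^{-n}.
\end{equation*}
All the arcs lie within distance $2\eta<1/2$ of $vt$.
So at most $1+\delta^{-1}e^{1/\delta}$ of them contain a given point, and (ii) follows.

Suppose that $t\in[t_{k-1},t_k]$ with $1\le k\le n$. Then
\begin{equation*}
 \sum_{j>k}r^j|t-t_j|\le\sum_{j>k}2^{-j}\,\frac{j-k+1}n\le\frac{3\cdot2^{-k}}n.
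\end{equation*}
Grouping the arcs according to $(\omega_1,\dots,\omega_k)$,
we see that their union has measure at most $\eta(6/n+2^{k-n})$.
Integration in $t$ gives the bound $8\eta/n$, which proves (iii).
\end{proof}

Fix $V$ as in Theorem~\ref{thm:beams}.
For $m\ge0$, let $\cC_m$ be the closure of $\{\rho\in\cB(V):\int\rho=m\}$
with respect to convergence in measure.
Note that $\cC_m+\cC_{m'}\subset\cC_{m+m'}$.

\begin{lem}\label{lem:erase}
Let $g\in\cC_m$, and let $I\subset[0,1]$ be a closed interval.
Then $g\,1_{\{t\notin I\}}\in\cC_m$.
\end{lem}

\begin{proof}
Multiplication by an indicator function preserves convergence in measure.
By additivity and homogeneity we may therefore assume that $g(x,t)=a(x-vt)$, with $v\in V$ and $m=1$.
Take $g_n$ from Lemma~\ref{lem:Bes}, where $[v,v+\eta]\subset V$.
Let $X_1,\dots,X_K$ be independent random points of $\T$ with density $a$, and put
\begin{equation*}
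 \rho(x,t)=\frac1K\sum_{k=1}^Kg_n(x-X_k,t).
\end{equation*}
Then $\rho\in\cB(V)$ and $\int\rho=1$.
The expectation of $\rho(\cdot,t)$ is $a*g_n(\cdot,t)$. So (i) gives
\begin{equation*}
 \int|\mathbb E\rho-g|\le\Delta(\eta):=\sup_{|y|\le2\eta}\|a(\cdot-y)-a\|_{L^1(\T)}.
\end{equation*}
Let $\Sigma'=\{(x,t):\dist(t,I)\ge\delta\}$. By (i), (ii) and independence,
\begin{equation*}
 \mathbb E\int_{\Sigma'}|\rho-\mathbb E\rho|^2\le\frac1K\int_{\Sigma'}g_n^2\le\frac CK.
\end{equation*}
Hence, for some choice of the points $X_k$,
\begin{equation*}
 \int_{\Sigma'}|\rho-g|\le\Delta(\eta)+\sqrt{C/K}.
\end{equation*}
By (iii), $\rho$ vanishes on $\T\times I$ outside a set of measure at most $2K/n$.
The rest of $\Sigma$ has measure at most $2\delta$.
We first take $\delta$ and $\eta$ small, then $K$ large, and then $n$ large.
Since $C$ does not depend on $n$, this makes $\rho$ as close in measure to $g1_{\{t\notin I\}}$ as we wish.
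\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:beams}]
We have to show that $\rho1_E\in\cC_m$ for $m=\int\rho$.
It suffices to treat one beam $\rho(x,t)=a(x-vt)$.
Since $a(x-v't)\to a(x-vt)$ in $L^1(\Sigma)$ as $v'\to v$, we may assume that $v\in V$.

Divide $\T$ into equal arcs $A_p$.
Approximating $E$ in measure and taking the arcs short enough, we may also assume that
\begin{equation*}
 E=\bigcup_p\{(x,t):x-vt\in A_p,\ t\notin I_p\},
\end{equation*}
where each $I_p$ is a finite union of closed intervals.
Then $\rho1_E$ is the sum over $p$ of the functions $(a1_{A_p})(x-vt)\,1_{\{t\notin I_p\}}$.
Repeated application of Lemma~\ref{lem:erase} to each of them completes the proof.
\end{proof}

\section{The lower bound for waves}\label{sec:induction}

We first formulate two induction hypotheses and three lemmas, and deduce Theorem~\ref{thm:wave} from them.
The lemmas are proved in Subsections~\ref{ss:base}--\ref{ss:tree}.

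\subsection{The induction hypotheses}\label{ss:hyp}

A \emph{test} is a pair $(w,s)$ of bounded functions on $\Sigma$, with $w$ complex and $s$ real.
For a wave $u$ and a function $\rho\ge0$, let
\begin{equation*}
 \cE(u,\rho;w,s)=\left|\int w\left(e^{is\re u}-e^{-s^2\rho/4}\right)\right|.
\end{equation*}
Smallness of this quantity means that, as far as the test can tell,
$\re u$ is a centered Gaussian variable of variance $\rho/2$.

Let $c\ge0$ and $L\in\N$.
We consider \emph{data} consisting of
\begin{itemize}
\item a point $p_0\in\Z\times\R$, a nonempty bounded open interval $V$ and a set $\Lambda$ of $L$ consecutive integers;
\item a function $\rho$, a set $E\subset\Sigma$ and a finite set $\cT$ of tests;
\item numbers $\Xi\in\R$ and $0<\ve<1$.
\end{itemize}

We say that $\mathrm A(c,L)$ holds if, for all data with $\rho\in\cB(V)$,
there exist a wave $u$ of type $(p_0,V,\Lambda)$ with lowest frequency greater than $\Xi$,
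and a set $Z\subset\Sigma$, such that
\begin{gather}
 \|u\|^2\le\int\rho+\ve,\qquad|Z|<\ve, \label{A1}\\
 \cE(u,\rho;w1_E,s)\le\ve\quad\text{for all }(w,s)\in\cT, \label{A2}\\
 \int_{E^c\cup Z}(u^*)^2\ge c\int_{E^c}\rho-\ve. \label{A3}
\end{gather}

We say that $\mathrm B(c,L)$ holds if, for all data with $\rho\in\cB(\overline V)$,
there exist such $u$ and $Z$ satisfying \eqref{A1} and, in place of \eqref{A2} and \eqref{A3},
\begin{gather}
 \cE(u,\rho1_E;w,s)\le\ve\quad\text{for all }(w,s)\in\cT, \label{B2}\\
 \int_{Z}(u^*)^2\ge c\int_{E^c}\rho-\ve, \label{B3}\\
 |\re u|\le\ve\quad\text{on }E^c\setminus Z. \label{B4}
\end{gather}
It is essential that the number $L$ of labels does not depend on the data.

\begin{lem}\label{lem:base}
$\mathrm A(0,1)$ holds.
\end{lem}

\begin{lem}\label{lem:AB}
$\mathrm A(c,L)$ implies $\mathrm B(c,L)$.
\end{lem}

\begin{lem}\label{lem:tree}
Let $n\in\N$ and $Q=2^n-1$. Then $\mathrm B(c,L)$ implies $\mathrm A(c',QL)$, where
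\begin{equation*}
 c'=\Big(1-\frac1Q\Big)c+\frac1Q\cdot\frac n{648}.
\end{equation*}
\end{lem}

\subsection{Proof of Theorem~\ref{thm:wave}}

Start from Lemma~\ref{lem:base}, and apply Lemmas~\ref{lem:AB} and \ref{lem:tree} alternately, $Q$ times each.
We obtain $\mathrm A(c,Q^Q)$ with
\begin{equation*}
 c=\frac n{648}\left(1-\Big(1-\frac1Q\Big)^Q\right)\ge\frac n{1296}.
\end{equation*}
Take $\rho=1$, $E=\emptyset$, $\Xi=0$ and $\Lambda=\{1,\dots,Q^Q\}$.
Then $\|u\|^2\le1+\ve$ and $\|u^*\|^2\ge c-\ve$.
For small $\ve$ this is the required wave.
\qed

\subsection{Proof of Lemma~\ref{lem:base}}\label{ss:base}

This is an elementary case of the central limit theorem for lacunary series (compare \cite{SZ}).
Let $\Lambda=\{\ell\}$ and $Z=\emptyset$. Condition \eqref{A3} is trivial.

Let $\delta>0$. Dividing each beam into equal parts, we write
\begin{equation*}
 \rho=\sum_{\nu=1}^Nb_\nu,\qquad b_\nu(x,t)=a_\nu(x-v_\nu t)\le\delta,\qquad v_1\le\dots\le v_N.
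\end{equation*}
Let $g_\nu$ be the Fourier partial sum of $\sqrt{a_\nu}$ of degree $d$,
where $d$ is so large that $\sum_\nu\|g_\nu-\sqrt{a_\nu}\|_{L^2(\T)}\le\delta$.
For a large integer $M$, let $H$ be the continuous function with $H(\xi_0)=h_0$
that has slope $v_1$ on $[\xi_0,M+d]$ and slope $v_\nu$ on $[M^{\nu-1}+d,M^\nu+d]$ for $2\le\nu\le N$.
Put
\begin{equation*}
 u(x,t)=\sum_{\nu=1}^N\sum_{|m|\le d}\hat g_\nu(m)\,e\Big((M^\nu+m)x+\big(\ell-H(M^\nu+m)\big)t\Big).
\end{equation*}
For large $M$ this is a wave of type $(p_0,V,\Lambda)$ with lowest frequency greater than $\Xi$,
and $\|u\|^2\le\int\rho$. Moreover,
\begin{equation*}
 u=\sum_\nu g_\nu(x-v_\nu t)\,e^{i\theta_\nu},
 \qquad
 \theta_\nu=2\pi\big(M^\nu x+(\ell-H(M^\nu))t\big).
\end{equation*}
Hence $y=\sum_\nu\sqrt{b_\nu}\cos\theta_\nu$ satisfies $\|\re u-y\|\le\delta$.

Let $(w,s)\in\cT$.
We use the expansion $e^{ir\cos\theta}=\sum_{k\in\Z}i^kJ_k(r)e^{ik\theta}$,
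in which the Bessel functions satisfy $|J_k(r)|\le|r/2|^{|k|}/|k|!$. It gives
\begin{equation*}
 \int_Ew\,e^{isy}
 =\sum_{k\in\Z^N}\int_Ew\prod_{\nu=1}^Ni^{k_\nu}J_{k_\nu}\big(s\sqrt{b_\nu}\big)\,e^{ik_\nu\theta_\nu},
\end{equation*}
and the series is dominated by a convergent series independent of $M$.
If $k\ne0$, then $\prod_\nu e^{ik_\nu\theta_\nu}$ is the product of $e(x\sum_\nu k_\nu M^\nu)$
and a function of $t$ of modulus one, and $|\sum_\nu k_\nu M^\nu|\to\infty$ as $M\to\infty$.
By the Riemann--Lebesgue lemma in $x$ and dominated convergence in $t$, the corresponding term tends to $0$.
Therefore
\begin{equation*}
 \lim_{M\to\infty}\int_Ew\,e^{isy}=\int_Ew\prod_\nu J_0\big(s\sqrt{b_\nu}\big).
\end{equation*}
For real $r$ we have $|J_0(r)|\le1$ and $|J_0(r)-e^{-r^2/4}|\le Cr^4$.
So the last product differs from $e^{-s^2\rho/4}$ by at most $Cs^4\delta\rho$.
It follows that
\begin{equation*}
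 \limsup_{M\to\infty}\cE(u,\rho;w1_E,s)
 \le\delta\|w\|_\infty\Big(\|s\|_\infty+C\|s\|_\infty^4\int\rho\Big).
\end{equation*}
Taking $\delta$ small and then $M$ large, we get \eqref{A2}.
\qed

\subsection{Proof of Lemma~\ref{lem:AB}}\label{ss:AB}

Let data for $\mathrm B(c,L)$ be given.
We may assume that $\cT$ contains the tests $(1_{E^c},1)$ and $(1_{E^c},\sqrt2)$.
Let $0<\delta<1$, take $\rho'\in\cB(V)$ from Theorem~\ref{thm:beams}, and put
$Y=\{|\rho'-\rho1_E|>\delta\}$. Then $|Y|<\delta$ and
\begin{equation*}
 \int_Y\rho'=\int\rho-\int_{Y^c}\rho'\ge\int_{E^c}\rho-\delta.
\end{equation*}
Apply $\mathrm A(c,L)$ with $\rho'$, $Y^c$ and $\delta$ in place of $\rho$, $E$ and $\ve$.
We obtain $u$ and $Z_0$ with $\|u\|^2\le\int\rho+\delta$, $|Z_0|<\delta$ and
\begin{equation*}
 \int_{Y\cup Z_0}(u^*)^2\ge c\int_{E^c}\rho-(c+1)\delta.
\end{equation*}
Treating $Y$ and $Y^c$ separately, we find for $(w,s)\in\cT$ that
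\begin{equation}\label{testB}
 \cE(u,\rho1_E;w,s)\le\delta\Big(1+2\|w\|_\infty+\tfrac14\|w\|_\infty\|s\|_\infty^2\Big).
\end{equation}

Let $Z_1=\{z\in E^c:|\re u(z)|>\ve\}$ and $\phi(y)=2-\cos y-\cos(\sqrt2\,y)$.
Applied to the two special tests, \eqref{testB} gives $\int_{E^c}\phi(\re u)\le7\delta$.
Fix $K>1$ with $K^{-2}(\int\rho+1)\le\ve/2$,
and let $\mu>0$ be the minimum of $\phi(y)$ for $\ve\le|y|\le K$.
By Chebyshev's inequality,
\begin{equation*}
 |Z_1|\le\frac\ve2+\frac{7\delta}\mu.
\end{equation*}
Neither $K$ nor $\mu$ depends on $\delta$.
Hence, if $\delta$ is small, $u$ and $Z=Y\cup Z_0\cup Z_1$ satisfy \eqref{A1} and \eqref{B2}--\eqref{B4}.
\qed

\subsection{Proof of Lemma~\ref{lem:tree}}\label{ss:tree}

Let data for $\mathrm A(c',QL)$ be given, with $\Lambda=\{\ell_0+1,\dots,\ell_0+QL\}$.
If $\rho$ vanishes identically, a wave with zero coefficients will do.
Otherwise let $\rho_0$ be the least positive value of $\rho$. Put
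\begin{equation*}
 D=E^c\cap\{\rho>0\},\qquad m=\int_D\rho=\int_{E^c}\rho,
\end{equation*}
and
\begin{equation*}
 \Lambda_q=\{\ell_0+(q-1)L+1,\dots,\ell_0+qL\},\qquad q=1,\dots,Q.
\end{equation*}

\medskip\noindent
{\bf Step 1. Splitting the density.}
Dividing each beam into equal parts, we write $\rho=\beta_1+\dots+\beta_R$,
where the $\beta_r$ are beams with nondecreasing velocities in $V$ and $\beta_r\le\rho_0/(2n)$.
For $z\in D$ we define the \emph{level} of $r$ at $z$ by
\begin{equation*}
 k_r(z)=\max\left\{1,\left\lceil n\,\frac{\beta_1(z)+\dots+\beta_r(z)}{\rho(z)}\right\rceil\right\}\in\{1,\dots,n\}.
\end{equation*}
It is nondecreasing in $r$.
The sum of the $\beta_r(z)$ with $k_r(z)\le k$ lies between $k\rho(z)/n-\rho_0/(2n)$ and $k\rho(z)/n$.
Hence
\begin{equation}\label{levelmass}
 \rho_k(z):=\frac1Q\sum_{r:\,k_r(z)=k}\beta_r(z)\ge\frac{\rho(z)}{2nQ},
 \qquad z\in D,\quad 1\le k\le n.
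\end{equation}

We list the pairs $(r,q)$, $1\le r\le R$, $1\le q\le Q$, in lexicographic order as
$(r(\nu),q(\nu))$, $\nu=1,\dots,N$, where $N=RQ$.
Let $b_\nu=\beta_{r(\nu)}/Q$, and let $v_\nu$ be its velocity.
Then $\rho=\sum_\nu b_\nu$ and $v_1\le\dots\le v_N$.
We shall choose waves $u_1,\dots,u_N$ in this order, with the labels of $u_\nu$ in $\Lambda_{q(\nu)}$.

\medskip\noindent
{\bf Step 2. The tree.}
Such waves determine, for each $z\in D$, numbers $q_k(z)$ and $y_k(z)$ as follows.
Let $q_1(z)=2^{n-1}$, and for $k=1,\dots,n$ let
\begin{equation}\label{yk}
 y_k(z)=\sum_{\nu:\ k_{r(\nu)}(z)=k,\ q(\nu)=q_k(z)}\re u_\nu(z),
\end{equation}
\begin{equation*}
 q_{k+1}(z)=
 \begin{cases}
  q_k(z)+2^{n-k-1}, & y_k(z)>0,\\
  q_k(z)-2^{n-k-1}, & y_k(z)\le0.
 \end{cases}
\end{equation*}
Then $q_1(z),\dots,q_n(z)\in\{1,\dots,Q\}$, while $q_{n+1}(z)$ is half an odd integer.
Each step is longer than all the later steps together. So
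\begin{equation}\label{sign}
 q_k(z)<q_{n+1}(z)\quad\text{if and only if}\quad y_k(z)>0.
\end{equation}
Put
\begin{equation*}
 D_{\nu,k}=\{z\in D:k_{r(\nu)}(z)=k,\ q_k(z)=q(\nu)\},
 \qquad
 E_\nu=E\cup\bigcup_{k=1}^nD_{\nu,k}.
\end{equation*}
If $k_{r(\nu)}(z)=k$, then $y_1(z),\dots,y_{k-1}(z)$, and hence $q_k(z)$,
involve only waves $u_{\nu'}$ with $r(\nu')<r(\nu)$.
Therefore \emph{the sets $D_{\nu,k}$ and $E_\nu$ are determined by $u_1,\dots,u_{\nu-1}$}.

For each $r$ and each $z\in D$, exactly one of the $Q$ indices $\nu$ with $r(\nu)=r$ satisfies $z\in E_\nu$.
Consequently, whatever the waves are,
\begin{equation}\label{masses}
 \sum_\nu b_\nu1_{D_{\nu,k}}=\rho_k\quad\text{on }D,
 \qquad
 \sum_\nu\int_{E_\nu^c}b_\nu=\Big(1-\frac1Q\Big)m.
\end{equation}

\medskip\noindent
{\bf Step 3. Choice of the waves.}
Along with the waves we follow finitely many sequences of bounded functions of the form
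\begin{equation}\label{W}
 W_\nu=W_{\nu-1}\exp\Big(1_{A_\nu}\big(is\re u_\nu+s^2b_\nu/4\big)\Big),
 \qquad\nu=1,\dots,N.
\end{equation}
They are of two kinds.
\begin{itemize}
\item[(a)]
For each $(w,s)\in\cT$, take $A_\nu=E$ and $W_0=w1_Ee^{-s^2\rho/4}$.
\item[(b)]
For each $k=1,\dots,n$, take $A_\nu=D_{\nu,k}$, $s=s_0$ and $W_0=\rho1_De^{-s_0^2\rho_k/4}$.
Here $s_0=2\sqrt{nQ/\rho}$ on $D$ and $s_0=0$ elsewhere.
\end{itemize}
In both cases $A_\nu\subset E_\nu$, and
\begin{equation}\label{Wstep}
 \left|\int(W_\nu-W_{\nu-1})\right|
 =\cE\Big(u_\nu,\ b_\nu1_{E_\nu};\ W_{\nu-1}1_{A_\nu}e^{s^2b_\nu/4},\ s\Big).
\end{equation}
The test on the right is determined by $u_1,\dots,u_{\nu-1}$.

Let $0<\eta<1$.
Suppose that $u_1,\dots,u_{\nu-1}$ and sets $Z_1,\dots,Z_{\nu-1}$ have been chosen,
and that $U=u_1+\dots+u_{\nu-1}$ is a wave with slopes in $V\cap(-\infty,v_{\nu-1})$.
Let $p_{\nu-1}$ be its end point, and let $V_\nu$ be the open interval between its largest slope and $v_\nu$.
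For $\nu=1$ we use the given point $p_0$ and $V_1=V\cap(-\infty,v_1)$.
In either case $\emptyset\ne V_\nu\subset V$ and $b_\nu\in\cB(\overline{V_\nu})$.

We obtain $u_\nu$ and $Z_\nu$ from $\mathrm B(c,L)$, applied with the type $(p_{\nu-1},V_\nu,\Lambda_{q(\nu)})$,
the function $b_\nu$, the set $E_\nu$, all the tests occurring in \eqref{Wstep},
and numbers $\Xi_\nu\ge\Xi$ and $\ve_\nu\le\eta$.
For $\nu\ge2$ we take $\Xi_\nu$ so large and $\ve_\nu$ so small that the conclusion of Lemma~\ref{lem:add} holds
for $U$, $Y=Z_1\cup\dots\cup Z_{\nu-1}$, $\Lambda$, $K=(\int\rho+1)^{1/2}$ and $\eta$.
Then $u_\nu$ continues $U$ and its slopes are smaller than $v_\nu$, so the construction can go on.

Finally, put
\begin{equation*}
 u=u_1+\dots+u_N,\qquad Z=Z_1\cup\dots\cup Z_N.
\end{equation*}
Then $u$ is a wave of type $(p_0,V,\Lambda)$ with lowest frequency greater than $\Xi$, and
\begin{equation}\label{res1}
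 \|u\|^2\le\int\rho+N\eta,\qquad|Z|\le N\eta.
\end{equation}
By \eqref{B2} and \eqref{Wstep}, each sequence \eqref{W} satisfies $|\int W_N-\int W_0|\le N\eta$.
In case (a) we have $W_N=w1_Ee^{is\re u}$, so that
\begin{equation}\label{res2}
 \cE(u,\rho;w1_E,s)\le N\eta\qquad\text{for }(w,s)\in\cT.
\end{equation}
In case (b), \eqref{yk} and \eqref{masses} give $W_N=\rho1_De^{is_0y_k}$,
and \eqref{levelmass} gives $s_0^2\rho_k/4\ge1/2$ on $D$.
Since $1-e^{-1/2}>1/3$, we obtain
\begin{equation}\label{cosine}
 \int_D\rho\,\big(1-\cos(s_0y_k)\big)\ge\frac m3-N\eta,\qquad k=1,\dots,n.
\end{equation}

\medskip\noindent
{\bf Step 4. The maximal function on $Z$.}
By Lemma~\ref{lem:add}, \eqref{B3} and \eqref{masses},
\begin{equation}\label{res3}
 \int_Z(u^*)^2\ge\sum_\nu\int_{Z_\nu}(u_\nu^*)^2-N\eta\ge c\Big(1-\frac1Q\Big)m-2N\eta.
\end{equation}

\medskip\noindent
{\bf Step 5. The maximal function on $D\setminus Z$.}
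Let $z\in D\setminus Z$.
If $\nu$ occurs in none of the sums \eqref{yk} at $z$, then $z\in E_\nu^c\setminus Z_\nu$,
and \eqref{B4} gives $|\re u_\nu(z)|\le\eta$.
For $\lambda=\ell_0+\lfloor q_{n+1}(z)\rfloor L$,
the function $T_\lambda u$ is the sum of the $u_\nu$ with $q(\nu)<q_{n+1}(z)$.
Thus, by \eqref{sign},
\begin{equation*}
 \Big|\re T_\lambda u(z)-\sum_{k=1}^n\max\{y_k(z),0\}\Big|\le N\eta,
 \qquad
 \Big|\re u(z)-\sum_{k=1}^ny_k(z)\Big|\le N\eta.
\end{equation*}
Since $|y|=2\max\{y,0\}-y$, it follows that
\begin{equation*}
 \sum_{k=1}^n|y_k|\le3u^*+3N\eta\qquad\text{on }D\setminus Z.
\end{equation*}

Let $\gamma=\frac1n\sum_{k=1}^n(1-\cos(s_0y_k))$, so that $0\le\gamma\le2$.
From $1-\cos y\le|y|$ we get
\begin{equation*}
 \frac{n\rho\gamma^2}{4Q}=\Big(\frac{n\gamma}{s_0}\Big)^2
 \le\Big(\sum_k|y_k|\Big)^2\le18(u^*)^2+18N^2\eta^2
 \qquad\text{on }D\setminus Z.
\end{equation*}
By \eqref{cosine} and $\gamma^2\ge\frac23\gamma-\frac19$ we have $\int_D\rho\gamma^2\ge m/9-N\eta$.
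The set $Z$ contributes at most $4\|\rho\|_\infty N\eta$ to this integral. Therefore
\begin{equation}\label{res4}
 \int_{D\setminus Z}(u^*)^2
 \ge\frac n{72Q}\Big(\frac m9-\big(1+4\|\rho\|_\infty\big)N\eta\Big)-N^2\eta^2.
\end{equation}

The number $N$ was fixed before $\eta$.
If $\eta$ is small enough, then \eqref{res1} and \eqref{res2} give \eqref{A1} and \eqref{A2},
and the sum of \eqref{res3} and \eqref{res4} gives \eqref{A3} with the constant $c'$.
\qed

\section{Proof of the main results}\label{sec:proof}

We state two lemmas which pass from waves to convex bodies, and prove the main results with them.
The lemmas themselves are proved in Subsections~\ref{ss:open} and \ref{ss:arc}.

\subsection{Two lemmas on convex bodies}

Fix a Schwartz function $\chi$ on $\R$ such that $\hat\chi$ is supported in $[-1/5,1/5]$ and $|\chi|\ge1$ on $[0,1]$.
Any even $\hat\chi\ge0$ with sufficiently large integral has the second property.
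Let
\begin{equation*}
 c_*=\frac1{2000\,\|\chi\|_{L^2(\R)}^4}.
\end{equation*}
We denote by $\cK_n$ the set of all $\Omega\in\cK$ for which there exist radii $R_1,\dots,R_{L_n}$
and a Schwartz function $F\ne0$ on $\R^2$ with the following two properties:
the support of $\hat F$ is compact and meets none of the curves $R_\lambda\partial\Omega$, and
\begin{equation}\label{Kn}
 \Big\|\max_{1\le\lambda\le L_n}|\sigma_{R_\lambda}^\Omega F|\Big\|_{L^2(\R^2)}^2\ge c_*n\,\|F\|_{L^2(\R^2)}^2.
\end{equation}
The set $\cK_n$ is invariant under invertible linear maps.

\begin{lem}\label{lem:open}
\begin{enumerate}
\item
$\cK_n$ is open in $\cK$.
\item
If $\Omega\in\cK_n$, then there exist radii $R_1',\dots,R_{L_n}'$ and a trigonometric polynomial $f\ne0$ with
\begin{equation*}
 \Big\|\max_{1\le\lambda\le L_n}|S_{R_\lambda'}^\Omega f|\Big\|_{L^2(\T^2)}^2\ge\frac{c_*n}2\,\|f\|_{L^2(\T^2)}^2.
\end{equation*}
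\item
If $\Omega\in\bigcap_n\cK_n$, then there exist $f\in L^2(\T^2)$ and $F\in L^2(\R^2)$ satisfying \eqref{fail}.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:arc}
For each $n\in\N$ there is a convex function $H_n\in C^\infty(\R)$, with $H_n''$ supported in $[1,2]$,
which has the following property.
Let $0<a\le1/(100L_n)$ and $\kappa>0$.
Let $G$ be a convex $C^1$ function on $[0,2a]$ with $G(0)=G'(0)=0$ and $G'\le1$,
and assume that, for some affine function $A$,
\begin{equation}\label{approx}
 |G(\xi)-A(\xi)-\kappa H_n(\xi/a)|\le\frac\kappa{20},\qquad a\le\xi\le2a.
\end{equation}
Then $\cK_n$ contains every $\Omega\in\cK$ such that
\begin{equation}\label{top}
 \Omega\cap\big([0,2a]\times[0,\infty)\big)=\{(\xi,\tau):0\le\xi\le2a,\ 0\le\tau\le1-G(\xi)\}.
\end{equation}
\end{lem}

\subsection{Proof of Theorems~\ref{thm:body}--\ref{thm:generic}}

\subsubsection{Proof of Theorem~\ref{thm:body}}

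Choose positive numbers $a_n$ with
\begin{equation}\label{an}
 a_{n+1}<\frac{a_n}2,\qquad a_n\le\frac1{100L_n},\qquad
 a_n\le2^{-n-2}\big(1+10\|H_n''\|_\infty\big)^{-n}.
\end{equation}
For $0<\kappa_n\le10a_n^2$ put $g_n(\xi)=\kappa_na_n^{-2}H_n''(|\xi|/a_n)$, $n\ge1$.
These functions are even and nonnegative, and their supports are disjoint.
We choose the numbers $\kappa_n$ and an even function $g_0\in C^\infty(\R)$ in one of two ways.

For (i), take $\kappa_n$ so small that $\|g_n\|_{C^n}\le2^{-n}$.
Take $g_0$ with $0<g_0\le1$ outside the origin and $g_0\le\kappa_n$ on $[a_n,2a_n]$ for all $n$.
A sum of bump functions on the sets $2^{j-1}<|\xi|<2^{j+1}$, $j\in\Z$,
with sufficiently small positive coefficients has these properties.

For (ii), take $\kappa_n=10a_n^2$ and $g_0=1$.

In both cases define the even convex function $G$ by
\begin{equation*}
 G''=\sum_{n\ge0}g_n,\qquad G(0)=G'(0)=0.
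\end{equation*}
By \eqref{an}, $G''$ is locally in $L^p$ for every $p<\infty$, and $G'\le1$ on $[0,1/2]$.
So $G$ is of class $C^{1,\alpha}$ for every $\alpha<1$.
Outside the origin it is smooth and $G''>0$.
In case (i) it is smooth everywhere.

On $[a_n,2a_n]$ the function $G(\xi)-\kappa_nH_n(\xi/a_n)$ has second derivative $g_0$.
It therefore differs from its tangent at the midpoint by at most
\begin{equation*}
 \frac{a_n^2}8\max_{[a_n,2a_n]}g_0\le\frac{\kappa_n}{20}.
\end{equation*}
Thus \eqref{approx} holds with $a=a_n$ and $\kappa=\kappa_n$.

Let $\psi$ be a smooth even convex function with $\psi''(0)>0$ and $\psi(\tau)=|\tau|$ for $|\tau|\ge1/2$.
Put
\begin{equation*}
 \Omega=\{(\xi,\tau):G(\xi)+\psi(\tau)\le1\}.
\end{equation*}
This is a centrally symmetric body in $\cK$.
The gradient of $G(\xi)+\psi(\tau)$ vanishes only at the origin, so $\partial\Omega$ is as smooth as $G$.
Outside the points $(0,\pm1)$ its curvature is
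\begin{equation*}
 \frac{G''\psi'^2+\psi''G'^2}{(G'^2+\psi'^2)^{3/2}}>0,
\end{equation*}
and so $\Omega$ is strictly convex.
In case (ii) we have $G''\ge1$.
Replacing $G''$ by $1$ in the last expression gives a positive continuous function on $\partial\Omega$,
so the curvature is bounded below.

Since $G\le1/2$ on $[0,1/2]$, condition \eqref{top} holds for each $a=a_n$.
By Lemma~\ref{lem:arc} we have $\Omega\in\bigcap_n\cK_n$,
and Lemma~\ref{lem:open}~(iii) completes the proof.
\qed

\subsubsection{Proof of Theorem~\ref{thm:polygon}}

Let $\Omega\in\bigcap_n\cK_n$ be the smooth body just constructed.
Let $P_N$ be the intersection of its $N$ supporting half-planes with outer normals
$(\cos\frac{2\pi j}N,\sin\frac{2\pi j}N)$, $j=1,\dots,N$.
Each boundary point of $\Omega$ has only one supporting line.
So $P_N$ has exactly $N$ sides, and it is equiangular.
Moreover $P_N\to\Omega$.
By Lemma~\ref{lem:open}~(i), for each $n$ we have $P_N\in\cK_n$ for all large $N$.
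Now \eqref{Kn} and Lemma~\ref{lem:open}~(ii) give (i).

For (ii), note that $L_n\le2^{n2^n}\le2^{4^n}$.
Given $L\ge16$, let $n\ge1$ be the largest integer with $2^{4^n}\le L$.
Then $\log_2\log_2L<2(n+1)\le4n$.
We apply Lemma~\ref{lem:open}~(ii) to a polygon in $\cK_n$ and add $L-L_n$ arbitrary radii.
\qed

\subsubsection{Proof of Theorem~\ref{thm:generic}}

By Lemma~\ref{lem:open} and Baire's theorem, it suffices to show that each $\cK_n$ is dense.
For this it is enough to approximate a polygon $P\in\cK$.
After a linear change of variables, a side of $P$ lies on the line $\tau=1$
and contains $(0,1)$ in its relative interior.
Fix $a\le1/(100L_n)$ so small that
\begin{equation*}
 P\cap\big([0,2a]\times[0,\infty)\big)=[0,2a]\times[0,1].
\end{equation*}
Define $G$ on $\R$ by $G''(\xi)=\kappa a^{-2}H_n''(\xi/a)$ and $G(0)=G'(0)=0$, and put
\begin{equation*}
 \Omega_\kappa=P\cap\{(\xi,\tau):\tau\le1-G(\xi)\}.
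\end{equation*}
For small $\kappa$, Lemma~\ref{lem:arc} shows that $\Omega_\kappa\in\cK_n$.
Since $\Omega_\kappa\to P$ as $\kappa\to0$, the theorem follows.
\qed

\subsection{Proof of Lemma~\ref{lem:open}}\label{ss:open}

(i) The Minkowski functional of $\Omega$ depends continuously on $\Omega\in\cK$, uniformly on compact sets.
Let $F$ and $R_\lambda$ be as in the definition of $\cK_n$.
If $\Omega'$ is close to $\Omega$, then the support of $\hat F$ meets no curve $R_\lambda\partial\Omega'$,
and $\sigma_{R_\lambda}^{\Omega'}F=\sigma_{R_\lambda}^\Omega F$ for all $\lambda$.

\noindent
(ii) We use the usual transference by periodization (compare \cite{KT}).
For a Schwartz function $g$ and $M\in\N$, let $g_M(z)=\sum_{m\in\Z^2}g(M(z+m))$.
Its Fourier coefficients are $M^{-2}\hat g(m/M)$,
and $g_M(z)=g(Mz)+O(M^{-3})$ uniformly on $[-1/2,1/2]^2$.
The functions $\sigma_{R_\lambda}^\Omega F$ are Schwartz functions,
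$F_M$ is a trigonometric polynomial,
and $S_{MR_\lambda}^\Omega F_M=(\sigma_{R_\lambda}^\Omega F)_M$.
Therefore, as $M\to\infty$,
\begin{gather*}
 M\|F_M\|_{L^2(\T^2)}\to\|F\|_{L^2(\R^2)},\\
 M\Big\|\max_\lambda|S_{MR_\lambda}^\Omega F_M|\Big\|_{L^2(\T^2)}
 \to\Big\|\max_\lambda|\sigma_{R_\lambda}^\Omega F|\Big\|_{L^2(\R^2)}.
\end{gather*}
We take $f=F_M$ with $M$ large.

\noindent
(iii) By \eqref{Kn} and (ii) we have $\|S_*^\Omega\|=\|\sigma_*^\Omega\|=\infty$.
For $k\in\N$ the set $\{f:\|S_*^\Omega f\|_{L^2}\le k\}$ is convex and symmetric.
It is closed by Fatou's lemma, because $S_R^\Omega f(z)$ is continuous in $f\in L^2$ for fixed $R$ and $z$.
If it had an interior point, then $\|S_*^\Omega\|$ would be finite.
By Baire's theorem these sets do not cover $L^2(\T^2)$.
The same argument applies to $\sigma_*^\Omega$.
\qed

\subsection{Proof of Lemma~\ref{lem:arc}}\label{ss:arc}

Let $u$ be the wave from Theorem~\ref{thm:wave}, written as in \eqref{wave} and regarded as a function on $\R^2$.
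Fix $B>\xi_J$, so that the points $s_j=1+\xi_j/B$ lie in $(1,2)$.
The points $(s_j,h_j)$ lie on the graph of a convex piecewise linear function on $\R$
whose corners are among them.
Mollifying it, we obtain a smooth convex function $H_n$, with $H_n''$ supported in $[1,2]$,
and then an integer $M\ge1$, such that
\begin{equation}\label{Hn}
 1<1+\frac\xi B<2\quad\text{and}\quad\Big|H_n\Big(1+\frac\xi B\Big)-h_j\Big|\le\frac1{10}
 \qquad\text{if }|\xi-\xi_j|\le\frac1{5M}.
\end{equation}

Put $F_0(x,t)=\chi(x/M)\chi(t)u(x,t)$.
The Fourier transform of its $j$-th term is supported in the rectangle
\begin{equation*}
 \Gamma_j=\Big\{(\xi,\tau):|\xi-\xi_j|\le\frac1{5M},\ |\tau-\ell_j+h_j|\le\frac15\Big\}.
\end{equation*}
These rectangles are disjoint, so $\|F_0\|_{L^2(\R^2)}^2=M\|\chi\|_{L^2(\R)}^4\|u\|^2$.
Integrating only over $[0,M]\times[0,1]$, we also get
\begin{equation}\label{F0}
 \Big\|\max_{1\le\lambda\le L_n}\big|\chi(x/M)\chi(t)\,T_\lambda u\big|\Big\|_{L^2(\R^2)}^2
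 \ge M\|u^*\|^2\ge c_*n\,\|F_0\|_{L^2(\R^2)}^2.
\end{equation}

Now let $a$, $\kappa$, $G$, $A$ and $\Omega$ be as in the lemma.
Define an invertible affine map $\Phi(\xi,\tau)=(\xi',\tau')$ by
\begin{equation*}
 \xi'=a\Big(1+\frac\xi B\Big),\qquad\tau'=1-A(\xi')+\kappa\tau,
\end{equation*}
and define $F$ by $\hat F=\hat F_0\circ\Phi^{-1}$.
Let $(\xi',\tau')\in\Phi(\Gamma_j)$. Then $a<\xi'<2a$, and \eqref{approx} and \eqref{Hn} give
\begin{equation}\label{height}
 \big|\tau'-\big(1-G(\xi')\big)-\kappa\ell_j\big|\le\kappa\Big(\frac15+\frac1{10}+\frac1{20}\Big)=0.35\,\kappa.
\end{equation}
In particular $\tau'>0$.
By \eqref{top}, for $R\ge1$ the point $(\xi',\tau')$ lies in $R\Omega$ if and only if
\begin{equation*}
 \tau'\le R\big(1-G(\xi'/R)\big),
\end{equation*}
and it is an interior point if the inequality is strict.
The derivative of the right side with respect to $R$ is $1+yG'(y)-G(y)$, where $y=\xi'/R$.
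By the assumptions on $G$, it lies between $1$ and $1+2a$.
Take $R_\lambda=1+\kappa(\lambda+\frac12)$ for $1\le\lambda\le L_n$.
Since $2a(\lambda+\frac12)\le0.03$, we obtain
\begin{equation}\label{threshold}
 \kappa(\lambda+0.5)\le R_\lambda\big(1-G(\xi'/R_\lambda)\big)-\big(1-G(\xi')\big)\le\kappa(\lambda+0.53).
\end{equation}

By \eqref{height} and \eqref{threshold}, the set $\Phi(\Gamma_j)$ lies in the interior of $R_\lambda\Omega$
if $\ell_j\le\lambda$, and is disjoint from $R_\lambda\Omega$ if $\ell_j>\lambda$.
Hence the support of $\hat F$ meets no curve $R_\lambda\partial\Omega$.
The function $F$ is obtained from $F_0$ by a linear change of variables, a modulation and multiplication by a constant,
and the same operations take $\chi(x/M)\chi(t)T_\lambda u$ to $\sigma_{R_\lambda}^\Omega F$.
So \eqref{Kn} follows from \eqref{F0}.
\qed

\section{The relation to circular partial sums}\label{sec:circle}

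Let $\Omega_j\to\Omega$ in $\cK$ and $F\in L^2(\R^2)$.
Then $\sigma_R^{\Omega_j}F(z)\to\sigma_R^\Omega F(z)$ for all $R$ and $z$, and so
\begin{equation*}
 \sigma_*^\Omega F\le\liminf_{j\to\infty}\sigma_*^{\Omega_j}F.
\end{equation*}
Any strong or weak type bound that is uniform over convex polygons therefore passes to the disc.
Theorem~\ref{thm:polygon} shows that there is no such strong type bound,
even if the normals to the sides are equally spaced.
The following two questions are left open.

\begin{rem}
Is $\sigma_*^\Omega$ of weak type $(2,2)$, uniformly in $\Omega\in\cK$?
On the torus, by Stein's theorem~\cite{Stein},
it is the weak type inequality that is equivalent to almost everywhere convergence in $L^2$.
Our construction does not contradict it.
Each application of Lemma~\ref{lem:tree} contributes only about $n/Q$ to our lower bound for $\|u^*\|^2$,
and successive contributions come from ever smaller sets, on which $u^*$ is correspondingly larger.
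\end{rem}

\begin{rem}
Is $\sigma_*^\Omega$ bounded on $L^2$ when the curvature of $\partial\Omega$
lies between two positive constants, in particular for the disc?
By Theorem~\ref{thm:body}, neither of the two bounds is sufficient alone.
Our waves use polygonal lines whose sides have lengths of entirely different orders,
and we do not know how to carry out the construction on a circle or on regular polygons.
\end{rem}

\end{document}
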